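\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}
\newcommand{\CP}{{\mathbb{CP}}{}^{2}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Aff}{\operatorname{Aff}}

\title[Infinitely many symplectic $4$-manifolds with $b_2^+=1$ and $c_1^2=1$]
{Infinitely many simply connected minimal symplectic $4$-manifolds with $b_2^+=1$ and $c_1^2=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many minimal symplectic $4$-manifolds that are homeomorphic to $\CP\#8\CPb$ and pairwise not deformation equivalent. Seiberg--Witten invariants can separate at most two such manifolds, and Stern asked whether more than two exist. Our examples are rational blowdowns of twisted fiber sums of Matsumoto's genus two fibration. We distinguish them by the fundamental groups of the complements of pairs of pseudoholomorphic curves in the canonical class.
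\end{abstract}

\maketitle

\section{Introduction}

The Dolgachev surfaces give infinitely many minimal symplectic $4$-manifolds homeomorphic to $\CP\#9\CPb$. With fewer than nine blow-ups, examples are hard to construct and much harder to tell apart. The first one was the Barlow surface \cite{Ba,Ko}, which is homeomorphic to $\CP\#8\CPb$. Further examples in this homeomorphism type come from rational blowdowns \cite{P,APY} and from Lefschetz fibrations and pencils \cite{AM,BK,B}. In particular, Akhmedov and Monden \cite{AM} obtained examples by one lantern substitution in a twisted fiber sum of two copies of Matsumoto's fibration. Fintushel and Stern \cite{FS3} found infinitely many smooth structures on $\CP\#8\CPb$, but their infinite family is not symplectic.

Stipsicz and Szab\'o \cite[Proposition 4.3]{SS} proved that, for fixed $m\le 8$, all minimal symplectic $4$-manifolds homeomorphic to $\CP\#m\CPb$ have the same Seiberg--Witten invariants up to sign. Stern saw in this ``one of our best hopes for finiteness in dimension 4'' and posed the following problem \cite[Problem 11]{St}; see also \cite{B}.

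\begin{quote}
Does $\CP\#m\CPb$ for $m<9$ support more than two irreducible symplectic structures that are not deformation equivalent?
\end{quote}

In this article we show that \emph{$\CP\#8\CPb$ supports infinitely many} (Theorem~\ref{main}). Here two symplectic manifolds are deformation equivalent if, after a diffeomorphism, their forms are joined by a path of symplectic forms. All but finitely many of our examples are not deformation equivalent to K\"ahler surfaces.

Our invariant is modeled on Nielsen fixed point theory \cite{J}. On the manifolds in question, the pseudoholomorphic curves in the canonical class are finitely many embedded surfaces of genus two. Taubes \cite{T} counts them with signs. We keep the surfaces themselves, and cancel two of opposite signs only when they are parallel. What remains, the \emph{core}, is a deformation invariant. In our examples the core contains two curves whose complement has a nonabelian affine representation, in which a meridian has prescribed large order. On a simply connected projective surface such a complement has abelian fundamental group, by Nori's theorem \cite{N}. Complements of curves were used earlier to define symplectic invariants, in the different setting of branch curves of high degree \cite{ADKY}.

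The construction follows the pattern of \cite{AM}. We form a twisted fiber sum of two copies of Matsumoto's manifold and blow down a $(-4)$-sphere made of a four-holed sphere and four disks, as in a lantern substitution \cite{EG}. We describe the fiber sum by involutions, in the spirit of \cite{FS2}, and do not use monodromy factorizations. The canonical curves then come from fixed points of a surface diffeomorphism, as in \cite{IP1}.

The paper is arranged as follows. Section~\ref{prelim} defines the core and collects the tools we need. Section~\ref{sums} describes the manifolds and their canonical curves for a general gluing. Section~\ref{family} specifies an infinite family of gluings. Section~\ref{proof} states and proves the main theorem.

\section{Preliminaries}\label{prelim}

We identify homology classes with their Poincar\'e duals.

\subsection{Configurations of surfaces}
Let $X$ be a closed, oriented, simply connected $4$-manifold, and let $K\in H_2(X;\Z)$ satisfy $K^2=1$.

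\begin{defn}
A \emph{configuration} is a finite set of embedded, connected, oriented surfaces in the class $K$, each labeled by a sign, such that any two meet transversely in exactly one point and no three have a common point.

Two members $C,D$ are \emph{parallel} if $C$ has a tubular neighborhood $N$ such that $D$ is a section of $N\to C$ and every other member meets $N$ in one fiber. A \emph{cancellation} deletes two parallel members of opposite signs. A \emph{core} is what remains after cancellations have been made until no more are possible.
\end{defn}

Being parallel is a symmetric relation, and it persists when other members are deleted.

\begin{lem}\label{core}
Any two cores of a configuration are isotopic. In particular, a cancellation does not change the isotopy class of the core.
\end{lem}

\begin{proof}
We use induction on the number of members and compare two possible first cancellations. If they involve disjoint pairs, each can be followed by the other, and the inductive hypothesis applies. Otherwise the pairs are $\{C,D\}$ and $\{D,C'\}$, where $C$ and $C'$ have the same sign. Sliding along the fibers of the two tubular neighborhoods moves $C$ to $D$ and then to $C'$, while preserving all remaining members. So the two cancellations give isotopic configurations.
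\end{proof}

\subsection{Curves in the canonical class}

\begin{prop}\label{invariance}
Let $(X,\omega)$ be a simply connected minimal symplectic $4$-manifold with $b_2^+=1$, whose canonical class satisfies $K^2=1$ and $K\cdot[\omega]>0$. For generic tame $J$, the $J$-holomorphic curves of genus two in the class $K$, with their usual signs, form a configuration. Up to isotopy, its core is independent of $J$ and is unchanged by deformations of $\omega$.
\end{prop}

\begin{proof}
The hypotheses are preserved by deformations. Take a path of symplectic forms and a generic path of tame almost complex structures. A somewhere injective curve of genus $g$ in a class $A$ has index $A^2-K\cdot A-2\delta$, where
\[
2g-2+2\delta=A^2+K\cdot A,\qquad \delta\ge0,
\]
and $\delta=0$ exactly when the curve is embedded. The index is even, so it is nonnegative for all such curves along the path. If $A^2<0$, these relations force the curve to be an exceptional sphere, contrary to minimality. Hence $A^2\ge0$, and the light cone lemma gives $K\cdot A\ge1$.

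Since $K^2=1$, a stable map in the class $K$ therefore has just one nonconstant component, and this component is somewhere injective. Its index is $-2\delta$, so it is embedded and has genus two. Thus the parametrized moduli space is a compact oriented $1$-manifold of embedded curves. Two distinct curves for the same $J$ meet transversely in one point, by positivity of intersections. Three distinct curves have a common point only in real codimension two, so this does not happen along the path.

For a generic path, the projection of the moduli space to the parameter interval has nondegenerate critical points with distinct critical values \cite[\S5]{T}. Between critical values the configuration moves by an isotopy. At a critical value two curves of opposite signs appear or disappear. They converge smoothly to a single curve, which meets the others transversely at distinct points. So they are parallel, and Lemma~\ref{core} applies.
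\end{proof}

We call this isotopy class the \emph{core of $(X,\omega)$}.

\subsection{Rational blowdown}
Let $U\subset Z$ be a symplectic sphere of square $-4$. Its rational blowdown $X$ is the symplectic sum of $(Z,U)$ and $(\CP,V)$, where $V$ is a smooth conic \cite{Go,FS1}. We have $H_2(X;\Q)\cong U^\perp\subset H_2(Z;\Q)$, and $K_X$ corresponds to $K_Z+\frac12U$. We need the following case of the compactness and gluing theorems for symplectic sums.

\begin{thm}[\cite{IP2,LR}]\label{gluing}
Let $J$ be a tame almost complex structure on $Z$ that is integrable near $U$ and makes $U$ holomorphic, and identify $U$ with $V$ biholomorphically. Then $X$ carries tame structures $J_\varepsilon$ degenerating to $Z\cup_{U=V}\CP$ as $\varepsilon\to0$, and stable $J_\varepsilon$-holomorphic maps of fixed genus and class subconverge to stable maps into this union.

Let $L\subset Z$ be a regular embedded curve of index zero that meets $U$ transversely in two points. For small $\varepsilon$ there is exactly one $J_\varepsilon$-holomorphic curve near the union of $L$ with the line through these two points. It is regular and has the same sign as $L$.
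\end{thm}

\subsection{Affine representations}
Let $\F$ be an algebraic closure of $\F_3$. For a commutative ring $R$, let $\Aff(R)$ be the group of maps $\zeta\mapsto a\zeta+b$ with $a\in R^\times$ and $b\in R$. We call $a$ the \emph{ratio}. We regard a homomorphism from a fundamental group to $\Aff(R)$ as a flat bundle of affine lines.

If $C,C'$ belong to a configuration, then $H_1(X\setminus C)=0$ because $K$ is primitive. Likewise $H_1(X\setminus(C\cup C'))=\Z$, and the two meridians are opposite generators.

\begin{lem}\label{finite}
There are only finitely many $t\in\F^\times$ for which some homomorphism $\pi_1(X\setminus(C\cup C'))\to\Aff(\F)$ has no global fixed point and has ratio $t$ on the meridian of $C$.
\end{lem}

\begin{proof}
Let $\mathcal M$ be the first homology of the infinite cyclic cover with coefficients in $\F$, and let $T$ be the deck transformation. Then $\mathcal M$ is finitely generated over $\F[T^{\pm1}]$. Since the complement has $H_1=\Z$, the map $T-1$ is onto $\mathcal M$. So $\mathcal M$ is a torsion module and has finite dimension over $\F$. A homomorphism as in the statement gives a nonzero class in the first cohomology twisted by $t$. For $t\ne1$ this makes $t^{\pm1}$ an eigenvalue of $T$ on $\mathcal M$.
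\end{proof}

\begin{lem}\label{deform}
Let $\{C,C',D\}$ be a configuration in which $C$ and $D$ are parallel. Let $\rho:\pi_1(X\setminus(C\cup C'))\to\Aff(\F)$ have ratio different from $1$ on the meridian of $C$. Let $\chi:\pi_1(X\setminus(C\cup D))\to\Z$ take the meridian of $D$ to $1$. Then there is a homomorphism
\[
\rho_s:\pi_1(X\setminus(C\cup C'\cup D))\to\Aff(\F[s^{\pm1}])
\]
whose ratio is $s^\chi$ times that of $\rho$, and which specializes to $\rho$ at $s=1$.
\end{lem}

\begin{proof}
Let $N$ be a tubular neighborhood of $C$ as in the definition of parallel. The meridian of $C$ is central in $\pi_1(N\setminus(C\cup C'))$, so its unique fixed point defines a flat section over this set. Over $N\setminus(C\cup C'\cup D)$, multiply the holonomy by the dilation of ratio $s^\chi$ about this section. Since $H_1(X\setminus C)=0$, the homomorphism $\chi$ vanishes outside the interior of $N$. Hence the modified bundle glues to the original one along $\partial N$.
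\end{proof}

\section{Twisted fiber sums and their canonical curves}\label{sums}

Let $F$ be a closed oriented surface of genus two.

\begin{defn}
A \emph{gluing datum} consists of orientation-preserving involutions $\sigma_1,\sigma_2$ of $F$, each with two fixed points, and disjoint simple closed curves $\gamma_1,\gamma_2$. We require that $\gamma_i$ be $\sigma_i$-invariant and contain both fixed points of $\sigma_i$, and that $\Sigma=F\setminus(\gamma_1\cup\gamma_2)$ be connected.
\end{defn}

Thus $\Sigma$ is a four-holed sphere, $E_i=F/\sigma_i$ is a torus, and $\gamma_i$ projects to an arc in $E_i$. Put $\psi=\sigma_2\sigma_1$.

\subsection{The manifolds}
Let the infinite dihedral group act on $F\times\R\times(\R/2\pi\Z)$ through the involutions
\[
(p,u,v)\mapsto(\sigma_1p,-u,-v),\qquad (p,u,v)\mapsto(\sigma_2p,2-u,-v).
\]
The quotient by the translation subgroup is a manifold $\widetilde Z$, the product of a circle with the mapping torus of $\psi$. It is foliated by the images of the surfaces $\{p\}\times\R\times S^1$, which we call \emph{leaves}. The full quotient has eight $A_1$ singularities. Let $Z$ be its resolution, with exceptional $(-2)$-spheres $R_1,\dots,R_8$. Then $Z$ has Euler characteristic $12$ and signature $-8$.

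The resolution of $(F\times S^2)/\Z_2$ is Matsumoto's manifold $T^2\times S^2\#4\CPb$ \cite{Ma}. Each of the halves $0\le u\le\frac12$ and $\frac12\le u\le1$ of $Z$ is the complement of a neighborhood of a genus two fiber in it. So $Z$ is a twisted fiber sum.

Choose coordinates $(\varphi,h)$ on a collar of $\gamma_i$ in which $\sigma_i(\varphi,h)=(-\varphi,-h)$. Choose a smooth map $(u,v):\Sigma\to(0,1)\times[0,\pi]$ such that $u=|h|$ near $\gamma_1$ and $u=1-|h|$ near $\gamma_2$. Near both curves, require $v=0$ for $h>0$ and $v=\pi$ for $h<0$. The closure of the orbit of its graph is smooth. Indeed, near $u=0$ it consists of the two annuli
\[
\{u=h,\ v=0\}\qquad\text{and}\qquad\{u=-h,\ v=\pi\},
\]
and similarly near $u=1$. Its image $\widetilde U\subset\widetilde Z$ is transverse to the leaves, so it has trivial normal bundle. It passes through all eight fixed points. The corresponding surface $U\subset Z$ is $\Sigma$ together with four disks. It is a sphere of square $(0-8)/2=-4$, and it meets each $R_j$ transversely once.

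Let $X$ be the rational blowdown of $U$. It has Euler characteristic $11$ and signature $-7$.

\subsection{The configuration of a datum}
A \emph{coincidence} is an unordered pair $\{p,q\}\subset F$ with $\sigma_1p=\sigma_2p=q$. Here $p\ne q$, because the two involutions have no common fixed point. Both points are fixed by $\psi$. We call the datum \emph{generic} if the fixed points of $\psi$ are nondegenerate and lie in $\Sigma$, and neither involution exchanges the two fixed points of the other. The \emph{sign} of a coincidence is the sign of $\det(1-d\psi_p)$, which is the same at $p$ and at $q$.

A coincidence determines a torus $L\subset Z$, the image of $\{p,q\}\times[0,1]\times S^1$. It meets $U$ transversely in two points. Joining $L$ to the line in $\CP$ through these points gives a surface of genus two in $X$. We choose the identification $U\cong V$ so that no three of these lines are concurrent.

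Suppose that $X$ is simply connected. The leaves and the $F$-directions give $Z$ an almost complex structure with $K_Z^2=0$ and $K_Z\cdot F=2$. The ten classes $F$, $K_Z$, $R_j$ span $H_2(Z;\Q)$, and $L$ has the same intersection numbers with them as $K_Z$. So all our genus two surfaces represent $K=K_X$, which has square $1$. With their signs they form a configuration $\mathcal C$. We use the same letter for a coincidence, for its image in $E_i$, and for the corresponding member of $\mathcal C$.

The next lemma does not assume that $X$ is simply connected. Given a set $\mathcal D$ of coincidences, let $F^\circ$, $\Sigma^\circ$ and $E_i^\circ$ be obtained by removing their points.

\begin{lem}\label{group}
The fundamental group of the complement in $X$ of the surfaces of $\mathcal D$ is the largest quotient of $\pi_1(F^\circ)$ with the following properties.
\begin{enumerate}[(i)]
\item The quotient map factors through both $\pi_1(E_1^\circ)$ and $\pi_1(E_2^\circ)$.
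\item The image of $\pi_1(\Sigma^\circ)$ is abelian. In this image the two points of each $D\in\mathcal D$ have the same meridian $\mu_D$, and $\prod_D\mu_D=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Remove the tori from the $i$th half of $Z$. The fundamental group of the result is the orbifold fundamental group modulo the elements having fixed points. This kills the circle factor and leaves $\pi_1(E_i^\circ)$. By van Kampen's theorem, (i) describes the complement of the tori in $Z$. Removing $U$ as well changes nothing, since $R_1$ provides a disk bounded by its meridian.

In $\CP$, the union of $V$ and the lines is a nodal curve, so its complement has abelian fundamental group \cite{De}. This group is generated by the meridians, with the single relation $\mu_V^2\prod_D\mu_D=1$. The gluing kills $\mu_V$ and therefore imposes exactly (ii).
\end{proof}

\begin{prop}\label{realize}
Suppose that a generic datum gives a simply connected $X$, and that the core of $\mathcal C$ is nonempty. Then $X$ has a minimal symplectic structure with $K\cdot[\omega]>0$ whose core is the core of $\mathcal C$.
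\end{prop}

\begin{proof}
We first arrange that the involutions preserve a common area form $\omega_F$. Choose $\sigma_i$-invariant area forms of equal total area. Since $\gamma_1,\gamma_2$ are independent in homology, the difference of the two forms has a primitive that pulls back to zero on both curves. The resulting Moser isotopy preserves $\gamma_1$ and $\gamma_2$. Conjugating $\sigma_2$ by it gives a path of data ending at an area-preserving one. A Hamiltonian perturbation makes the endpoint generic.

Now make the path, and the accompanying identifications $U\cong V$, generic. The manifolds $X$ form a smooth family. Three lines are concurrent only in codimension two. Fixed points of $\psi$ appear and disappear in births and deaths, each of which adds or removes two parallel surfaces of opposite signs. So the core does not change, and we may assume that $\omega_F$ exists. We may also assume that the map $(u,v)$ defining $U$ is constant near each point of a coincidence.

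Choose an invariant complex structure on $\widetilde U$, generic enough that the lines are not concurrent. Translation along the leaves identifies a neighborhood of $\widetilde U$ with $\widetilde U\times D^2$, and we give it the product complex structure. Extend this to an invariant almost complex structure $J$ on $\widetilde Z$ with $J\partial_u=\partial_v$. We require $J$ to preserve a plane field complementary to the leaves and to be positive on it with respect to $\omega_F$. Near the tori of the coincidences we take this plane field tangent to $F$. Then
\begin{equation}\label{positive}
\omega_F(\xi,J\xi)\ge0,\quad\text{with equality only for $\xi$ tangent to a leaf.}
\end{equation}
For large $c$, the form $c\,\omega_F+du\wedge dv$ tames $J$. Since $J$ is integrable near the eight fixed points, it induces an almost complex structure on $Z$, tamed by the usual local modification of this form. The sphere $U$ is holomorphic, so $X$ is symplectic.

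The torus $L$ of a coincidence is regular. Indeed, an element of the kernel of its normal operator solves $\partial_u\xi+J\partial_v\xi=0$. The integral of $\omega_F(\partial_u\xi,\partial_v\xi)$ over $L$ vanishes by Stokes' theorem. So $\xi$ is constant and fixed by $d\psi$, and hence zero. The sign of $L$ is that of $\det(1-d\psi)$; see \cite{IP1} or \cite[\S2.6]{Hu}.

Consider a limit, as in Theorem~\ref{gluing}, of stable maps in the class $K$. Count any components in $U=V$ as lying in $\CP$. The part in $Z$ then has class $K_Z-jU$, and the part in $\CP$ has degree $1+2j$, for some $j\in\Q$. Pairing with $R_1$ shows that $j$ is an integer, so $j\ge0$. Both $K_{\widetilde Z}$ and $[\omega_F]$ are pulled back from the mapping torus, so their product is zero. Since $\omega_F$ is positive on $U$, \eqref{positive} gives $j\le0$.

Thus $j=0$. The part in $\CP$ is a line. The part in $Z$ gives an invariant union of closed leaves in $\widetilde Z$ with intersection number $2$ with $F$. Such a union comes from a coincidence or from a $\sigma_1$-invariant orbit of $\psi$ of period two. In the second case one involution exchanges the fixed points of the other, which is excluded. There are no additional components $R_j$, because $L$ already has class $K_Z$.

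By Theorem~\ref{gluing}, for small $\varepsilon$ the $J_\varepsilon$-holomorphic curves in the class $K$ are regular and form a configuration isotopic to $\mathcal C$. The same holds for nearby generic almost complex structures. Since $\mathcal C$ is nonempty, $K$ is represented by a connected holomorphic curve of positive square. This gives $K\cdot[\omega]>0$. It also gives minimality: an exceptional class is represented by a holomorphic cycle, so it could not have intersection number $-1$ with this curve.
\end{proof}

\section{An infinite family of gluing data}\label{family}

Let $r$ be a large integer, and put
\[
M=2r+1,\qquad \Lambda=\{(x,y)\in\Z^2: x\equiv y \bmod 2\}.
\]
Write $\|x\|$ for the distance from $x$ to $2\Z$.

\subsection{The first involution}
On the torus $T_1=\R^2/(2\Z)^2$, let $\sigma_1$ be the translation by $(1,1)$. Consider the graphs
\begin{align*}
\beta_1:&\quad y_1(x)=M\|x\|-\frac{2r}{2r+1}\,x,\qquad 0\le x\le 2r+1,\\
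\beta_2:&\quad y_2(x)=M\|x\|-\frac{2r}{2r-1}\,x,\qquad 0\le x\le 2r-1,
\end{align*}
with their corners slightly rounded. In $T_1$ both run from $z=(0,0)$ to $z'=(1,1)$. Their union is an essential simple closed curve. To see this, use the coordinate $w=(M\|x\|-y)/2$ to identify $T_1$ with $\R^2/(2\Z\times\Z)$. The shear $(x,w)\mapsto(x-2w,w)$ then carries the two arcs to the straight segments from $(0,0)$ to $(\pm1,r)$.

Remove small round disks about $z$ and $z'$, and identify their boundary circles by a reflection. This gives a genus two surface $F$, on which $\sigma_1$ induces an involution with two fixed points. Let $\gamma_1$ be the identified circle, and let $W$ be a small invariant collar of it. Let $\gamma_2$ be a parallel copy of $\beta_1\cup\beta_2\subset T_1$ that misses $W$. Inside $W$, close up $\beta_1$ and $\beta_2$ to disjoint simple closed curves, each crossing $\gamma_1$ once and turning less than once around $W$. Collapsing the arc $\gamma_1/\sigma_1$ identifies $E_1$ with $\R^2/\Lambda$.

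\subsection{The second involution}
Let $T_2=\R^2/(2\Z)^2$ have coordinates $(\xi,\eta)$, and let $\delta>0$ be small. Choose a smooth, even, $2$-periodic function $\kappa$ with $\kappa(\xi)+\kappa(\xi+1)=2$, such that
\begin{itemize}
\item $\kappa=-4+\delta$ for $|\xi|\le\frac12-\delta$;
\item $\kappa$ increases on $[\frac12-\delta,\frac12+\delta]$, and is affine on the part of this interval where $-4+2\delta\le\kappa\le6-2\delta$.
\end{itemize}
Put $\sigma_2(\xi,\eta)=(\xi+1,\eta+\kappa(\xi))$. In the coordinates $(\xi,y')$, where $y'=\eta+(\kappa(\xi)-1)/2$, this is again the translation by $(1,1)$.

Remove disks about $(0,1)$ and its image, and identify their boundaries as before. Identify the resulting surface with $F$ so that the new circle becomes $\gamma_2$ and
\[
\gamma_1=\{\eta=0\},\qquad \beta_1=\{\xi=\tfrac12\},\qquad \beta_2=\{\xi=\tfrac32\},
\]
with $\eta$ increasing along $\beta_1$ and $\beta_2$. This is possible because, in both surfaces, the four curves cut the surface into two annuli in the same pattern. Near $\gamma_1\cup\beta_1\cup\beta_2$ we take the identification independent of $\delta$. We now have a gluing datum, with $E_2=\R^2/\Lambda$.

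Let $h_i:H_1(F)\to H_1(E_i)=\Lambda\to\Z$ be given by the second coordinate. Both $h_1$ and $h_2$ vanish on $\gamma_1$ and $\gamma_2$. Let $\alpha$ be a loop that misses $\gamma_1$ and crosses $\gamma_2$ once, oriented so that $h_1(\alpha)=2$. The $y'$-coordinates of the two removed disks in the strip $0<\eta<2$ differ by $5$, so $h_2(\alpha)=\pm5$. Interchanging the two annuli in the identification changes this sign. We choose the identification so that
\begin{equation}\label{heights}
h_1(\beta_1)=1,\quad h_1(\alpha)=2,\qquad h_2(\beta_1)=2,\quad h_2(\alpha)=5.
\end{equation}
Let $X_r$ be the resulting $4$-manifold.

\begin{lem}\label{homeo}
$X_r$ is homeomorphic to $\CP\#8\CPb$.
\end{lem}

\begin{proof}
By Lemma~\ref{group}, $\pi_1(X_r)$ is the quotient of $H_1(F)$ by the kernels of the two maps to $\Lambda$. The curve $\gamma_i$ dies in $E_i$ and has class $\pm(2,0)$ in the other torus, and $\Lambda/\langle(2,0)\rangle\cong\Z$ by the second coordinate. Hence
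\[
\pi_1(X_r)=\Z\langle\beta_1,\alpha\rangle/(\ker h_1+\ker h_2).
\]
This is trivial because the matrix in \eqref{heights} has determinant $1$. Now apply Freedman's theorem \cite{Fr}.
\end{proof}

\subsection{Crossings}\label{crossings}
A \emph{crossing} is a pair of points
\[
P=(a+x,\,y_1(a+x)),\qquad Q=(b+x,\,y_2(b+x))
\]
in the plane, with $a,b\in\Z$ and $0<x<1$, such that both coordinates of $P-Q$ are odd integers. The crossings correspond to the points of $\beta_1\cap\sigma_1\beta_2$ outside $W$. (No such point has an integer first coordinate, since $M$ and $M-2$ are coprime.) We call the part of either graph over $[m,m+1]$ a \emph{rising} strand if $m$ is even, and a \emph{falling} strand if $m$ is odd. A crossing involves one strand of each kind. Up to an overall sign, its intersection sign is $(-1)^a$.

Put
\[
\theta=M\left(x-\tfrac12\right),\qquad \tau=\frac{a+x}{M}+\frac{b+x}{M-2}\in(0,2).
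\]
The second coordinate of $P-Q$ is $b-a+\tau+2(-1)^a\theta$. So at a crossing
\begin{equation}\label{level}
\theta=\lambda-(-1)^a\,\tau/2,\qquad \lambda\in\Z,\quad |\lambda|\le r+1.
\end{equation}
The crossing is determined by $(a,b,\lambda)$. The $y$-coordinate of its rising point minus that of its falling point is
\begin{equation}\label{k}
k=2\lambda+(-1)^a(b-a).
\end{equation}

We attach one more integer to a crossing. Let $\beta^+\subset F$ be a copy of $\beta_1$ pushed slightly in the direction of increasing $y$. Lift $\beta^+\cup\sigma_1\beta^+$ to the plane, from which disks about the points of $\Lambda$ have been removed. Let $\Omega$ be the winding function of these oriented curves, which increases by one when a strand is crossed downward. It satisfies
\begin{equation}\label{equivariance}
\Omega(\,\cdot+\ell)=\Omega+\tfrac12(\ell_x-M\ell_y)\qquad\text{for }\ell\in\Lambda.
\end{equation}
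Away from $W$ and for $0\le x\le1$ we normalize it, in the limit of a small push, by
\[
\Omega(x,y)=Mr+\sum_{m=0}^{2r}\left\lfloor\frac{y_1(m+x)-m-y}{2}\right\rfloor .
\]
For a crossing, put $e=\Omega(P)+\Omega(Q)$.

\begin{lem}\label{table}
If $a+b=1$ then $e\le2r+2$, and if $a+b\ge5$ then $e\ge4r-1$. For $a+b=3$ the values are
\[
\begin{array}{c|cccc}
(a,b)&(0,3)&(2,1)&(1,2)&(3,0)\\ \hline
k&2\lambda+3&2\lambda-1&2\lambda-1&2\lambda+3\\
e-3r&\lambda+3&\lambda+1&\lambda+3&\lambda+1
\end{array}
\]
Near the endpoints of the two graphs, $\Omega=r^2+O(1)$, with an error bounded independently of $r$.
\end{lem}

\begin{proof}
Translate $P$ by $-(a,a)$, which raises $\Omega$ by $ra$. The $m$th term of the sum is then the integer part of $a-m+\frac{m-a}{2M}$ if $m\equiv a\pmod 2$. Otherwise it is the integer part of $a-m+\frac{m-a}{2M}-(-1)^a\theta$. Since $\sum_m(a-m)=M(a-r)$, we obtain
\begin{equation}\label{omega}
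\Omega(P)=(r+1)a-\left\lfloor\frac a2\right\rfloor+\sum_{m\not\equiv a}\left\lfloor\frac{m-a}{2M}-(-1)^a\theta\right\rfloor .
\end{equation}
By \eqref{level} and the inequality $\tau>a/M$, each term of the last sum is at least $-(-1)^a\lambda$. Equality holds when $a+b\le3$, since then $\tau<1$. There are $r$ terms if $a$ is even and $r+1$ if $a$ is odd. By \eqref{equivariance},
\[
\Omega(Q)=\Omega(P)+(r+1)(b-a)+(-1)^aM\lambda .
\]
Consequently
\[
e\ \ge\ ra+(r+1)b+\lambda+\begin{cases}0&a\text{ even},\\1&a\text{ odd},\end{cases}
\]
with equality when $a+b\le3$. Together with \eqref{k} and $|\lambda|\le r+1$, this proves the statements about crossings.

Formula \eqref{omega} holds all along $\beta_1$. With $a=0$ and $x\to0$ it gives $\Omega=r^2$. By \eqref{equivariance}, translation by $(M,1)$ or $(M-2,1)$ changes $\Omega$ by $0$ or $-1$. Finally, $\Omega$ varies by a bounded amount in each lifted half of $W$.
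\end{proof}

\subsection{Coincidences}\label{sheets}
For $p\in\Sigma$ with $q=\sigma_2p\in\Sigma$, take representatives in the strip $0<\eta<2$ and put
\[
H(p)=y'(q)-y'(p)=\eta(q)-\eta(p)+1-\kappa(\xi(p)).
\]
This is an odd integer of absolute value at most $5$, and $H(q)=-H(p)$. The set
\[
\Delta'=\{H=3\}=\{0<\eta<2,\ -\kappa(\xi)-2<\eta<-\kappa(\xi)\}
\]
is an open disk in $\Sigma$, disjoint from $\Delta''=\sigma_2\Delta'=\{H=-3\}$. Let $\Delta\subset E_2$ be their common image.

The disk $\Delta'$ has three parts. On the \emph{first sheet}, $\kappa$ is affine, $p$ is near $\beta_1$, and $q$ is near $\beta_2$. On the \emph{second sheet}, $\kappa$ is affine, $p$ is near $\beta_2$, and $q$ is near $\beta_1$. The two sheets are joined by a band on which $\eta(p)>2-2\delta$ and $\eta(q)<2\delta$. On this band both points lie in $W$, with $p$ on the side of $z'$ and $q$ on the side of $z$.

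On either sheet, order the pair $\{p,q\}$ so that the point near $\beta_1$ comes first. The sheet then becomes a piece of the graph of $\sigma_2$ over the annulus about $\beta_1$. It is parametrized by the two $\eta$-coordinates, and it converges in $C^1$ to $\beta_1\times\beta_2$ as $\delta\to0$. The two sheets induce the same orientation on $\beta_1\times\beta_2$, because $\kappa$ is increasing on this annulus. The fixed point index of $\psi$ is, up to an overall sign, the intersection number of the graphs of $\sigma_1$ and $\sigma_2$. We conclude the following.

\begin{lem}\label{twotoone}
For small $\delta$, the coincidences that lie in $\Delta$ and outside $W$ correspond two-to-one to the crossings, with one coincidence on each sheet. Up to an overall sign, the sign of such a coincidence is $(-1)^a$.
\end{lem}

Fix such a $\delta$, much smaller than the distance from $\beta_1$ to $\beta^+$. Make the datum generic by conjugating $\sigma_1$ by a diffeomorphism that preserves $\gamma_1$ and is close to the identity. This does not affect Lemma~\ref{twotoone}. Let $\mathcal C_r$ be the resulting configuration in $X_r$. When working in $E_1$, we move the coincidences under consideration to their crossings by a small isotopy.

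\section{Symplectic $4$-manifolds with $b_2^+=1$ and $c_1^2=1$}\label{proof}

\begin{thm}\label{main}
For all large $r$, the manifold $X_r$ is homeomorphic to $\CP\#8\CPb$ and carries a minimal symplectic structure. Each deformation class of symplectic manifolds contains only finitely many of the $X_r$. In particular, $\CP\#8\CPb$ supports infinitely many irreducible symplectic structures that are pairwise not deformation equivalent.
\end{thm}

Let $n\equiv2\pmod3$ be a sufficiently large integer, and let $r\ge2n$. Let $t\in\F$ be a primitive $n$th root of unity. We take $n>3^7$, so that $t$ has degree at least $8$ over $\F_3$. Let $C_0,C_1\in\mathcal C_r$ be the coincidences on the first sheet with
\[
(a,b,\lambda)=(0,3,2)\qquad\text{and}\qquad(a,b,\lambda)=(0,3,n+2).
\]
We first construct a representation for their complement. We then use it to show that neither surface can be cancelled.

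\begin{lem}\label{rep}
There is a homomorphism $\rho:\pi_1(X_r\setminus(C_0\cup C_1))\to\Aff(\F)$ with no global fixed point, whose ratios on the two meridians are $t$ and $t^{-1}$.
\end{lem}

\begin{proof}
Let $\Gamma_0\subset\Sigma$ be the union of the subarcs of $\beta_1$ and $\beta_2$ that join the points of $C_0$ to those of $C_1$. Let $I_1,I_2\subset E_1$ be their images. The arc $I_1$ is rising and $I_2$ is falling. They have the same endpoints and meet in $n-1$ interior points. The rising strands are mutually disjoint in $E_1$, so every other rising strand crosses $I_2$ exactly $n$ times.

\smallskip\noindent\emph{A flat bundle on $E_1^\circ$.}
Define $\phi:\Lambda\to\F_3$ by $\phi(x,y)=y+nx$. Let $\widetilde I$ be the lift of $I_2$ to the plane that starts at the point $P$ of $C_0$. Take the trivial bundle with fiber $\F$ over the plane cut along all the translates $\widetilde I+\ell$. Let crossing $\widetilde I+\ell$ in the direction of the rising strands act by the dilation with ratio $t$ and center $\phi(\ell)$. Let $\ell\in\Lambda$ act on the fibers by adding $\phi(\ell)$. The quotient is a flat bundle on $E_1^\circ$.

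The translates met by a rising strand differ successively by $(0,2)$. If we measure the fiber coordinate from the center of the next translate, each passage acts by
\[
g(\zeta)=t\zeta-2=t\zeta+1 .
\]
Since $g^n$ is the identity, the $n$ passages together add $2n$ to the original fiber coordinate.

Let $\nu$ be the flat section along the two graphs that has value $0$ at the origin. After $i$ complete rising strands its value is $2ni$. Its two terminal values differ by $2n=\phi(2,0)$, so $\nu$ is single-valued on the closed curve $\beta_1\cup\beta_2\subset T_1$.

Consider a crossing whose rising point lies over $[2i,2i+1]$ and whose falling point lies over $[2i'+1,2i'+2]$. Suppose that $\nu=2n(i+\epsilon)$ at the rising point, with $\epsilon\in\{0,1\}$. At the falling point, $\nu=2n(i'+1)$. The two points differ by $(2i-2i'-1,k)\in\Lambda$. So the two values of $\nu$ are identified over $E_1$ exactly when
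\begin{equation}\label{match}
k+n\equiv2n\epsilon\pmod3 .
\end{equation}
This holds for $C_0$, where $k=7$ and $\epsilon=0$, and for $C_1$, where $k=2n+7$ and $\epsilon=1$. At the point $P$ of $C_0$, the section $\nu$ is the center of the local monodromy by construction. The same holds at the point $P$ of $C_1$, because $g^n$ is the identity. By \eqref{match} it holds at all four points of $C_0$ and $C_1$.

\smallskip\noindent\emph{Its pullback to $F^\circ$.}
It follows that $\nu$ extends to a flat section over $\Sigma^\circ$, and that condition (ii) of Lemma~\ref{group} holds. The closed curve $I_1-I_2$ is $n$ times a cycle in the rising annulus of $T_1$. Hence every loop in $F\setminus\Gamma_0$ has ratio $1$, and acts by a translation. This translation is zero for loops in $\Sigma\setminus\Gamma_0$, since they fix $\nu$.

We measure a translation as $\phi$ of the displacement minus the change in $\nu$. For a push-off of $\beta_1$ it is
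\[
\phi(M,1)-2n(r+1)=1-n .
\]
For small $x_0>0$, consider the loop that follows $\beta_1$ from $x=x_0$ to $x=x_0+2$ and returns by a vertical segment of length $2/M$. This segment joins opposite sides of $\beta_1\cup\beta_2$ and meets no other strand. So the loop crosses $\gamma_2$ once. Its displacement is $(2,-2)$, so it represents $-\alpha$ modulo $\gamma_1$ and $\gamma_2$. Its translation is $\phi(2,-2)-2n=-2$.

Since $(1-n,2)\equiv(2,5)\pmod 3$, equation \eqref{heights} shows that the holonomy on $F\setminus\Gamma_0$ is translation by $h_2$ modulo $3$. In particular there is no global fixed point.

\smallskip\noindent\emph{Descent to $E_2^\circ$.}
Carry out the same construction on $E_2$, using $y'$ in place of $\phi$ and an arc from $C_0$ to $C_1$ in the first sheet in place of $I_2$. The preimage of this arc in $F$ is isotopic to $\Gamma_0$. Since $H=3$ on $\Delta'$, all lifts of the arc in the strip $0<\eta<2$ have the same center. So the pullback to $F^\circ$ has a flat section over $\Sigma^\circ$, the same meridians as above, and holonomy $h_2$ on $F\setminus\Gamma_0$. The two pullbacks are therefore isomorphic. This is condition (i) of Lemma~\ref{group}.
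\end{proof}

\begin{lem}\label{nocancel}
Let $C$ be $C_0$ or $C_1$, and let $D\in\mathcal C_r$ have the opposite sign. Then $C$ and $D$ are not parallel in the configuration $\{C_0,C_1,D\}$.
\end{lem}

\begin{proof}
Suppose that they are, and let $\chi$ and $\rho_s$ be given by Lemma~\ref{deform}. By Lemma~\ref{group}, the holonomy of $\rho_s$ over $\Sigma^\circ$ is abelian. It contains a dilation of ratio $t^{\pm1}$. So there is a unique flat section $\nu_s$ over $\Sigma^\circ$, and it specializes to $\nu$ at $s=1$. At each of the six punctures, $\nu_s$ is the unique fixed point of the local monodromy. Hence its values at the two points of each coincidence are identified over $E_1$ and over $E_2$. Setting $s=1$ gives:
\begin{equation}\label{star}
\text{the values of $\nu$ at the two points of $D$ agree over $E_1$ and over $E_2$.}
\end{equation}
We will use the following observation twice. Suppose that a loop $f$ has $\chi(f)\ne0$, and that a nonzero power of $\rho_s(f)$ fixes $\nu_s$. That power has only one fixed point, so $\rho_s(f)$ fixes $\nu_s$, and therefore $\rho(f)$ fixes $\nu$.

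\smallskip\noindent\emph{Step 1: consequences of the second involution.}
Over $E_2$, condition \eqref{star} says that $H\equiv0\pmod3$ at $D$. So $D$ lies in $\Delta$. Choose a closed disk in $\Delta$ containing $C_0$, $C_1$ and $D$ in its interior. Its boundary has trivial holonomy by Lemma~\ref{group}(ii), and so does $\gamma_1$. Hence, outside this disk, $\rho_s$ factors through $\Lambda/\langle(2,0)\rangle\cong\Z$. Let $f$ be the generator with $y'=1$.

A path in $\Sigma$ from $\Delta'$ to $\Delta''$ projects to $f^3$, so $\rho_s(f)^3$ fixes $\nu_s$. But $\rho(f)$ is a nontrivial translation. By the observation, $\chi(f)=0$. So $\chi$ vanishes on $F\setminus(\Delta'\cup\Delta'')$. Let $\Gamma\subset\Delta'\cup\Delta''$ be the preimage of an arc in $\Delta$ from $C$ to $D$. Then, up to an overall sign, $\chi$ is given on $F^\circ$ by the intersection number with $\Gamma$.

\smallskip\noindent\emph{Step 2: locating $D$.}
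Since $\chi$ factors through $\pi_1(E_1^\circ)$, we have $\Gamma\cdot\sigma_1\beta^+=\Gamma\cdot\beta^+$. Lift the two arcs of $\Gamma$ to the plane, starting at the points $P$ and $Q$ of $C$. The total change of $\Omega$ along these lifts is then
\begin{equation}\label{change}
\pm\,\Gamma\cdot(\beta^++\sigma_1\beta^+)=\pm2\,\Gamma\cdot\beta^+ .
\end{equation}
By \S\ref{sheets}, the arcs follow $\beta_1$ and $\beta_2$ except where they pass through the band in $W$, and $|\Gamma\cdot\beta^+|\le1$. Also $e(C)=3r+3+\lambda(C)$ lies between $3r+5$ and $3r+n+5$.

If $D$ lies in $W$, the lifts end near endpoints of the graphs or their translates by $(2,0)$. By Lemma~\ref{table} the total change is $2r^2-e(C)+O(1)$. This contradicts \eqref{change}. So $D$ corresponds to a crossing, and $a$ is odd by Lemma~\ref{twotoone}.

If $D$ is on the first sheet, then $\Gamma\cdot\beta^+=0$, and the lifts end at the points $P$ and $Q$ of $D$. Thus $e(D)=e(C)$.

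Suppose that $D$ is on the second sheet. One arc follows $\beta_1$ to $z'$ and returns along $\beta_2$. The other follows $\beta_2$ back to $z$ and continues along $\beta_1$. Their lifts end at $Q+(2,0)$ and $P$, where $P,Q$ are the points of $D$. By \eqref{equivariance} and \eqref{change}, $e(D)-e(C)+1\in\{0,\pm2\}$.

In both cases Lemma~\ref{table} forces $(a,b)=(1,2)$ or $(3,0)$. Put $d=\lambda(D)-\lambda(C)$. The table leaves the following possibilities.
\begin{enumerate}[(A)]
\item $D$ is on the first sheet, and either $(a,b,d)=(1,2,0)$ or $(a,b,d)=(3,0,2)$. Then $k(D)-k(C)=\pm4$.
\item $D$ is on the second sheet, $d$ is odd, and $|d|\le5$.
\end{enumerate}

\smallskip\noindent\emph{Step 3: consequences of the first involution.}
The rising strand of $D$ belongs to $\beta_2$ and has $b\in\{0,2\}$. In $E_1$ it meets the falling strand containing $I_2$ at
\[
\theta=\lambda'-\frac{3-b}{2(M-2)},\qquad \lambda'\in\Z .
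\]
By \eqref{level}, this value is larger than that of the crossing $(0,3,\lambda')$ and smaller than that of $(a,b,\lambda')$. So the number $j$ of times this strand crosses $I_2$ before reaching $D$ is
\begin{equation}\label{j}
j=\max(d+1,0)\ \text{ if }C=C_0,\qquad j=\min(n+d+1,n)\ \text{ if }C=C_1 .
\end{equation}
In particular $j\le6$ or $n-j\le6$.

Let $\zeta\in\F_3$ be the value of $\nu$ on this strand before its first passage through $I_2$, measured from the center there. Over $E_1$, condition \eqref{star} requires $\zeta'=g^j(\zeta)$ to lie in $\F_3$. We have
\[
(1-t)\zeta'-1=t^j\big((1-t)\zeta-1\big).
\]
The expressions $(1-t)\zeta-1$ and $(1-t)\zeta'-1$ are nonzero polynomials in $t$ over $\F_3$ of degree at most one. Since $t^n=1$ and $t$ has degree at least $8$, the equation is impossible if $2\le j\le6$ or $2\le n-j\le6$.

If $j=1$, it forces $\zeta=0$, so the first passage leaves $\nu$ unchanged. If $j=n-1$, it forces $\zeta'=0$, so the last passage leaves $\nu$ unchanged. Thus $j\in\{0,1,n-1,n\}$, and \eqref{match} applies to $D$ with the same $\epsilon$ as for $C$. Therefore $k(D)\equiv k(C)\pmod3$. This excludes (A).

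\smallskip\noindent\emph{Step 4: excluding \textup{(B)}.}
Since $d$ is odd, \eqref{j} rules out $j=1$ and $j=n-1$. So $j$ is $0$ or $n$. In the cylinder $E_1\setminus\{x\in\Z\}$, let $\mathcal A$ be the annulus formed by $I_1\cup I_2$ and the disks these arcs enclose. The rising strand of $D$ joins $D$ to an end of the cylinder without meeting $I_1\cup I_2$. So $D\notin\mathcal A$.

Let $f'$ be the generator of $\pi_1(\mathcal A)$, based on $I_2$. The loop formed by $I_1$ and $I_2$ is $(f')^{\pm n}$. It fixes $\nu_s$, because the sections along $I_1$ and $I_2$ agree at both endpoints. On the other hand, $\rho(f')$ does not fix $\nu$, because consecutive translates of $\widetilde I$ have different centers. By the observation, $\chi(f')=0$.

We now compute $\chi(f')$ directly. The loop $f'$ is freely homotopic to the vertical circle $x=x_*$ midway between $C_0$ and $C_1$. So $\pm\chi(f')$ is the signed number of lines $x\in x_*+2\Z$ crossed by the two lifts of $\Gamma$. For a crossing with $a+b=3$, add the number of these lines between the origin and $P$ to the number between the origin and $Q$. The result is $2$ if $x<x_*$ and $3$ if $x>x_*$. It is the same for $C$ and $D$, since $|d|\le5$. The additional translation by $(2,0)$ found in Step 2 contributes one more line. Hence $\chi(f')=\pm1$, a contradiction.
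\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The homeomorphism type is given by Lemma~\ref{homeo}. Let $n$ be the largest integer with $n\equiv2\pmod3$ and $2n\le r$. The surfaces $C_0$ and $C_1$ have the same sign. By Lemma~\ref{nocancel}, no cancellation can delete either of them while both are present. So both belong to the core of $\mathcal C_r$. By Proposition~\ref{realize}, $X_r$ has a minimal symplectic structure with this core. It is irreducible by \cite{HK}.

Suppose that infinitely many $X_r$ are deformation equivalent to one symplectic manifold $X$. By Proposition~\ref{invariance}, the core of each of them is carried to the core of $X$ by a diffeomorphism. By Lemma~\ref{rep}, the complements of pairs in this one finite configuration then have affine representations without global fixed points for roots of unity $t$ of arbitrarily large order. This contradicts Lemma~\ref{finite}.
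\end{proof}

\begin{cor}
All but finitely many $X_r$ are not deformation equivalent to a K\"ahler surface.
\end{cor}

\begin{proof}
Such a surface would be minimal of general type with $c_1^2=\chi_h=1$. These surfaces form finitely many complex deformation classes \cite{Gi}, and each of those determines one symplectic deformation class.
\end{proof}

\begin{rmk}
The core is a symplectic invariant, and we do not decide which of the $X_r$ are diffeomorphic. By \cite[Proposition 4.3]{SS}, Theorem~\ref{main} leaves two alternatives. Either there are infinitely many pairwise nondiffeomorphic symplectic manifolds homeomorphic to $\CP\#8\CPb$ with the same Seiberg--Witten invariants, or a single closed simply connected smooth $4$-manifold carries infinitely many inequivalent symplectic structures.
\end{rmk}

\begin{rmk}
Our construction produces only $c_1^2=1$. It answers Stern's question for $m=8$ and does not address $m\le7$.
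\end{rmk}

\end{document}
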